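\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts}

\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\beginProof}{\par{\bf Proof: }}
\newcommand{\QED}{{\bf Q.E.D.}\par\medskip}
\newcommand{\BC}{{\bf C}}
\newcommand{\BF}{{\bf F}}
\newcommand{\BP}{{\bf P}}
\newcommand{\BZ}{{\bf Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\crd}{crd}
\DeclareMathOperator{\rcd}{rcd}

\begin{document}
\title{A sharp bound for the essential dimension of $p$-subgroups of
Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every prime $p$ and every $n$, the least $N$ such that all
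finite $p$-subgroups of the complex Cremona group of rank $n$ embed into
$\GL_N(\BC)$. For $p=2$ it equals $2^n$. The same method gives the least
dimension of a rationally connected variety on which a given extraspecial
group acts faithfully, and the Cremona dimension of several other families of
non-abelian $p$-groups.
\end{abstract}

\section{Introduction}

This note answers the following question: how large a linear group is needed
to accommodate all finite $p$-subgroups of the Cremona group
$\Cr_n(\BC)=\Bir(\BP^n)$? Assume that $n\geq p-1$ and write $n=m(p-1)+t$ with
$0\leq t\leq p-2$. We prove that every finite $p$-group of birational
transformations of a rationally connected $n$-fold has a faithful complex
representation of dimension at most
$$
p^m+t\,,
$$
and that some subgroup of $\Cr_n(\BC)$ needs exactly this dimension (Theorem
\ref{sharp}). By the theorem of Karpenko and Merkurjev \cite{KM}, the least
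dimension of a faithful representation of a $p$-group is its essential
dimension. So this is also the largest essential dimension of a $p$-subgroup of
$\Cr_n(\BC)$. The bound follows from an inequality between the dimension of a
variety and the central characters of a finite group acting on it (Theorem
\ref{main}). The inequality also shows that an extraspecial group of order
$p^{1+2k}$ needs a rationally connected variety of dimension $k(p-1)$, and we
show that this dimension suffices except for the quaternion group. Lastly, we
compare the Cremona dimension of groups of class two with the complexity of
bilinear maps. For instance, if $p$ is odd and $p\geq2f-2$, then a Sylow
$p$-subgroup of $\GL_3(\BF_{p^f})$ embeds into $\Cr_n(\BC)$ if and only if
$n\geq(2f-1)(p-1)$.

That some bound depending only on $n$ exists follows from the work of
Prokhorov and Shramov \cite{PS} and Birkar \cite{Bi} on the Jordan property.
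Duncan, Heath and Urech \cite{DHU} studied the best such bound for all finite
subgroups of $\Cr_n$. They computed it for $n\leq2$ and showed that it grows at
least exponentially. For $n<p-1$ the answer to our question is $n$: Xu
\cite{Xu} deduced from a fixed point theorem of Haution \cite{Ha1} that the
$p$-subgroups are then abelian of rank at most $n$. See \cite{Ha2} for recent
refinements in this range. For arbitrary $n$, Koll\'ar and Zhuang \cite[\S3]{KZ}
obtained the optimal bound $pn/(p-1)$ for the rank of an abelian $p$-group
acting faithfully on a rationally connected $n$-fold. This is the result
closest to ours. Its proof represents Chern numbers by invariant zero-cycles,
and they give an example showing that this step fails for non-abelian groups.
Dolgachev \cite{Do} asked whether the Cremona dimension of a group is at most
its essential dimension, and compared the two in many examples, including the
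extraspecial groups. For $p$-groups, Theorem \ref{sharp} is the optimal
inequality in the opposite direction.

As in \cite{Ha1} and \cite{KZ}, the factor $p-1$ comes in part from the
denominators of the Todd class. We use them through the filtration of Euler
characteristics by the dimension of supports, which is due to Esnault, Levine
and Wittenberg \cite{ELW}. The non-abelian group is removed by twisting with a
generic torsor, and its representations reappear through a divisibility
property from \cite{KM}. What we add are two ways of lowering the dimension of
the support of a sheaf while keeping its Euler characteristic prime to $p$. One
uses the central elements outside the commutator subgroup, and the other uses
those inside it.

Two questions are not settled here. We obtain no bound for the representations
of arbitrary finite subgroups of $\Cr_n(\BC)$, although for nilpotent ones we
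get the asymptotically exact value $2^n$. Also, for the non-abelian group of
order $p^3$ and exponent $p^2$ with $p\geq5$, our variety of minimal dimension
is rationally connected, and we do not know whether a rational one exists.

\section{Euler characteristics}

Throughout, $p$ is a fixed prime and $v_p$ is the $p$-adic valuation. In this
section $F$ denotes a field containing $\BC$. For a coherent sheaf $\cF$ on a
projective $F$-scheme $Z$ we set
$\chi(\cF):=\sum_j(-1)^j\dim_FH^j(Z,\cF)$. Let $G_0(Z)_{\leq d}$ be the subgroup
of the Grothendieck group of coherent sheaves generated by the sheaves whose
support has dimension at most $d$. It is generated by the classes $[\cO_W]$ of
the integral closed subschemes $W$ of dimension at most $d$
\cite[Example 15.1.5]{Fu}. A line bundle $L$ is generically trivial on each such
$W$, and therefore
\begin{equation}\label{drop}
(1-[L])\cdot G_0(Z)_{\leq d}\subset G_0(Z)_{\leq d-1}\,.
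\end{equation}
Let $\delta(Z)\in\{0,1,2,\dots,\infty\}$ be the least $d$ such that $\chi$ takes
a value prime to $p$ on $G_0(Z)_{\leq d}$. The following fact is known from
\cite{ELW}. We include the short argument.

\begin{lemma}\label{point}
If $\delta(Z)$ is finite, then $Z$ has a closed point $x$ with
$$
v_p([F(x):F])\leq\frac{\delta(Z)}{p-1}\,.
$$
\end{lemma}
\beginProof
Put $d=\delta(Z)$. There is an integral closed subscheme $W$ of dimension $d$
with $\chi(\cO_W)$ prime to $p$. Let $\rho:W'\to W$ be a projective resolution
of singularities. The class $[R\rho_*\cO_{W'}]-[\cO_W]$ lies in
$G_0(Z)_{\leq d-1}$, so $\chi(\cO_{W'})$ is prime to $p$ as well. The $d$-th
Todd polynomial becomes an integral polynomial in the Chern classes after
multiplication by an integer $\mu$ with $v_p(\mu)=\lfloor d/(p-1)\rfloor$
\cite[Lemma 1.7.3]{Hi}. By the Riemann--Roch formula
\cite[Cor. 15.2.1]{Fu}, the number $\mu\chi(\cO_{W'})$ is thus the degree of a
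zero-cycle with integral coefficients on $W'$, and hence of one on $Z$. One of
the points of this cycle has the required property.
\QED

The next result says that $\delta$ drops when one divides by an elementary
abelian group.

\begin{theor}\label{cut}
Let $Y$ be a smooth connected projective $F$-variety of dimension $n$ with
$\chi(\cO_Y)$ prime to $p$. Let $E\cong(\BZ/p)^s$ act faithfully on $Y$ over
$F$, and let $\pi:Y\to Z$ be an $E$-invariant morphism to a projective
$F$-scheme. Then
$$
\delta(Z)\leq n-\frac{p-1}p\,s\,.
$$
\end{theor}
\beginProof
Let $\widehat E$ be the character group of $E$, let $\Lambda=\BF_p[\widehat E]$
be the representation ring modulo $p$, and let $J\subset\Lambda$ be the
augmentation ideal. For any basis $\psi_1,\dots,\psi_s$ of $\widehat E$ and
$u_i=1-\psi_i$ one has
\begin{equation}\label{ring}
\Lambda=\BF_p[u_1,\dots,u_s]/(u_1^p,\dots,u_s^p)\,,\qquad J=(u_1,\dots,u_s)\,.
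\end{equation}
An $E$-equivariant coherent sheaf $\cF$ on $Y$ has an equivariant Euler
characteristic $\chi_E(\cF)\in\Lambda$. By assumption $\chi_E(\cO_Y)\notin J$.
Hence there is a largest integer $c$, with $0\leq c\leq n$, for which there is
an equivariant coherent sheaf $\cF$ satisfying
\begin{equation}\label{max}
{\rm codim}\,({\rm Supp}\,\cF)\geq c\,,\qquad\chi_E(\cF)\notin J^{c+1}\,.
\end{equation}

Write the support of $\cF$ as a union of reduced invariant closed subschemes,
on each of which $E$ permutes the irreducible components transitively. A product
of powers of their ideal sheaves annihilates $\cF$. Filtering $\cF$ accordingly
and passing to a suitable graded piece, we may assume that $\cF$ is an
$\cO_W$-module for one such subscheme $W$. The codimension of $W$ is exactly
$c$, because otherwise $\cF$ would satisfy (\ref{max}) for $c+1$.

Let $I\subset E$ be the subgroup acting trivially on $W$. As $E$ is abelian,
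$I$ is also the subgroup acting trivially on any one component $W_0$ of $W$.
The local ring of $Y$ at the generic point of $W_0$ is regular of dimension $c$.
The group $I$ acts faithfully on it and trivially on its residue field. Since
the characteristic is zero, $I$ acts faithfully and linearly on the cotangent
space of this ring. Thus
\begin{equation}\label{inertia}
\rk I\leq c\,.
\end{equation}

Let $\psi\in\widehat E$ be trivial on $I$. The stabilizer $E_0$ of $W_0$ acts on
$F(W_0)$ with kernel $I$. By Kummer theory there is a non-zero element of
$F(W_0)$ on which $E_0$ acts by $\psi$. Transporting it to the other components,
we get an invertible rational function $h$ on $W$ on which $E$ acts by $\psi$.
Let $\cI\subset\cO_W$ be the ideal sheaf of the sections $a$ such that $ah$ is
regular. The inclusion of $\cI$ and multiplication by $h$ give equivariant maps
$$
\cI\otimes\cF\to\cF\,,\qquad\cI\otimes\cF\otimes\psi\to\cF\,,
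$$
which are isomorphisms at the generic points of $W$. Their kernels and cokernels
are supported in codimension at least $c+1$. By the maximality of $c$, their
equivariant Euler characteristics lie in $J^{c+2}$. Consequently
\begin{equation}\label{kill}
(1-\psi)\,\chi_E(\cF)\in J^{c+2}\,.
\end{equation}

Choose the basis in (\ref{ring}) so that $\psi_1,\dots,\psi_{s-\rk I}$ are
trivial on $I$. Let $y$ be the non-zero homogeneous part of $\chi_E(\cF)$ of
lowest degree in the $u_i$. Its degree is at most $c$ by (\ref{max}). So
(\ref{kill}) gives $u_iy=0$ for $i\leq s-\rk I$, which means that every monomial
of $y$ is divisible by $u_i^{p-1}$ for all these $i$. With (\ref{inertia}) we get
$$
c\geq(p-1)(s-\rk I)\geq(p-1)(s-c)\,,
$$
that is, $c\geq(p-1)s/p$.

Finally, $\chi_E(\cF)\neq0$ in $\Lambda$, so some character $\psi$ has
multiplicity prime to $p$ in $\sum_j(-1)^jH^j(Y,\cF)$. By the Leray spectral
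sequence this multiplicity is the alternating sum of the Euler characteristics
of the $\psi$-eigensheaves of the $R^j\pi_*\cF$. These sheaves have supports of
dimension at most $n-c$. Hence $\delta(Z)\leq n-c$.
\QED

{\bf Remark: }As $\delta(Z)\geq0$, the theorem contains the bound
$s\leq pn/(p-1)$ of Koll\'ar and Zhuang \cite[\S3]{KZ}. We shall need the sheaf
on $Z$ as well as this inequality.

\section{Central subgroups and twisted forms}

Let $G$ be a finite group. If $V$ is a finite-dimensional complex representation
of $G$, then $G$ acts on the field $\BC(V)$ of rational functions. A {\bf
semilinear representation} over $\BC(V)$ is a finite-dimensional
$\BC(V)$-vector space $M$ with an additive action of $G$ such that
$g(ax)=g(a)g(x)$ for $a\in\BC(V)$ and $x\in M$. The next lemma is a form of the
index computation in \cite[\S4]{KM}.

\begin{lemma}\label{div}
Let $N$ be a central subgroup of $G$ which acts trivially on $V$, and let
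$\lambda$ be a character of $N$. Assume that an integer $b$ divides the
dimension of every complex representation of $G$ on which $N$ acts by
$\lambda$. Then $b$ divides the dimension of every semilinear representation
$M$ over $\BC(V)$ on which $N$ acts by $\lambda$.
\end{lemma}
\beginProof
The translates of a basis of $M$ generate a $G$-stable finitely generated
$\BC[V]$-submodule $M_0$ of rank $\dim M$. Let $\BC$ denote the residue field at
the origin of $V$. A finite free resolution of $M_0$ shows that
$$
\dim M=\sum_j(-1)^j\dim_\BC{\rm Tor}_j^{\BC[V]}(M_0,\BC)\,.
$$
These groups are the homology of the Koszul complex
$M_0\otimes_\BC\bigwedge^\bullet V^*$. So they are complex representations of
$G$ on which $N$ acts by $\lambda$.
\QED

We shall combine this with the following observation.
\begin{itemize}
\item[($*$)] If a central element of order $p$ lies in $[G,G]$ and acts on a
complex representation by a scalar different from $1$, then $p$ divides the
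dimension of that representation.
\end{itemize}
This holds because the element has determinant $1$.

We also recall the twisting construction. Let $N$ be the kernel of $G$ on $V$,
and put $K=\BC(V)$ and $F=K^G$. Then $K/F$ is Galois with group $G/N$. If $Z$ is
a complex projective variety with an action of $G/N$, then $G$ acts diagonally
on $Z_K=Z\times_\BC\Spec K$. The quotient ${}^VZ:=Z_K/G$ is a projective
$F$-variety whose base change to $K$ is $Z_K$. By Galois descent, coherent
sheaves on ${}^VZ$ correspond to $G$-equivariant coherent sheaves on $Z_K$ on
which $N$ acts trivially. This correspondence preserves Euler characteristics,
dimensions of supports and the property of being a line bundle.

\begin{theor}\label{main}
Let $X$ be a smooth connected complex projective variety of dimension $n$ with
$\chi(\cO_X)$ prime to $p$, and let $G$ be a finite subgroup of $\Bir(X)$. Let
$A$ be a central elementary abelian $p$-subgroup of $G$. Put
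$$
B=A\cap[G,G]\,,\qquad r=\rk B\,,\qquad s=\rk A/B\,.
$$
Then $n\geq(p-1)s/p$. Assume moreover that $z\in B$ is non-trivial, and that
$p^e$ divides the dimension of every irreducible representation of $G$ on which
$z$ acts non-trivially. Then
\begin{equation}\label{ineq}
n\geq(p-1)\Big(r+e-1+\frac sp\Big)\,.
\end{equation}
\end{theor}
The hypothesis on $X$ holds for every $p$ if $X$ is rationally connected, since
then $\chi(\cO_X)=1$.

\beginProof
By regularization of the action and equivariant resolution of singularities, we
may assume that there are equivariant morphisms
$$
X\longrightarrow Y\longrightarrow Z
$$
of smooth projective $G$-varieties with $\BC(Y)=\BC(X)^B$ and
$\BC(Z)=\BC(X)^A$. Changing the model of $X$ does not change $\chi(\cO_X)$. The
variety $Y$ is birational to $X/B$, which has rational singularities. Hence
$H^j(Y,\cO_Y)\cong H^j(X,\cO_X)^B$. The other eigenspaces of $B$ in
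$H^j(X,\cO_X)$ are representations of $G$, and their dimensions are divisible by
$p$ by ($*$). Thus $\chi(\cO_Y)$ is prime to $p$.

Let $V$ be a representation of $G$ with kernel $B$, and put $K=\BC(V)$. As $A$
is central, the action of $A/B$ on the first factor of $Y_K$ commutes with the
diagonal action of $G$. It therefore descends to a faithful action on ${}^VY$
over $K^G$, and the morphism ${}^VY\to{}^VZ$ is invariant. By Theorem \ref{cut}
there is a $G$-equivariant coherent sheaf $\cF$ on $Z_K$ on which $B$ acts
trivially, with $\chi(\cF)$ prime to $p$ and with support of dimension
\begin{equation}\label{first}
d\leq n-\frac{p-1}p\,s\,.
\end{equation}
Since $d\geq0$, this proves the first assertion.

Now choose characters $\lambda_1,\dots,\lambda_r$ of $A$ whose restrictions form
a basis of the character group of $B$, in such a way that
$$
\lambda_1(z)\neq1\,,\qquad\lambda_2(z)=\dots=\lambda_r(z)=1\,.
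$$
The $\lambda_i$-eigensheaf of $A$ in the direct image of $\cO_X$ on $Z$ has rank
one by Kummer theory. It is $G$-equivariant because $A$ is central. As $Z$ is
smooth, its double dual is a $G$-equivariant line bundle $L_i$, on which $A$
acts by $\lambda_i$. We use the same letter after extending scalars.

Let $0\leq a_2,\dots,a_r\leq p-1$ be integers which are not all zero. The
cohomology groups of $\cF\otimes L_2^{a_2}\otimes\dots\otimes L_r^{a_r}$ are
semilinear representations over $K$, on which $B$ acts by the non-trivial
character $\prod\lambda_i^{a_i}$. By Lemma \ref{div} with $N=B$ and by ($*$),
their dimensions are divisible by $p$. Expanding the product, we find
\begin{equation}\label{unit}
\chi\Big([\cF]\cdot\prod_{i=2}^r(1-[L_i])^{p-1}\Big)\equiv\chi(\cF)
\not\equiv0\pmod p\,.
\end{equation}

Let $V'$ be the direct sum of $V$ and a representation with kernel
$\langle z\rangle$. Then $V'$ has kernel $\langle z\rangle$, and $K'=\BC(V')$
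contains $K$ compatibly with the actions. The element $z$ acts trivially on
$\cF\otimes_KK'$ and on $L_2,\dots,L_r$. So these sheaves descend to ${}^{V'}Z$,
and (\ref{unit}) holds there. By (\ref{drop}),
$$
\delta({}^{V'}Z)\leq d-(r-1)(p-1)\,.
$$
Lemma \ref{point} now provides a closed point $x$ of ${}^{V'}Z$ whose degree
satisfies
\begin{equation}\label{second}
v_p(\deg x)\leq\frac d{p-1}-(r-1)\,.
\end{equation}

The preimage $x'$ of $x$ in $Z_{K'}$ is a $G$-stable finite $K'$-scheme of
degree $\deg x$. Hence $H^0(x',L_1)$ is a semilinear representation over $K'$ of
dimension $\deg x$, on which $z$ acts by $\lambda_1(z)\neq1$. Lemma \ref{div}
with $N=\langle z\rangle$ gives $v_p(\deg x)\geq e$. Together with
(\ref{first}) and (\ref{second}) this is (\ref{ineq}).
\QED

\section{The bound for the essential dimension and other applications}

For a finite group $G$, let $\crd(G)$ be its {\bf Cremona dimension}, the least
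$n$ such that $G$ embeds into $\Cr_n(\BC)$. Let $\rcd(G)$ be the least dimension
of a rationally connected complex variety $X$ such that $G$ embeds into
$\Bir(X)$. Clearly $\rcd(G)\leq\crd(G)$. Quotients of rationally connected
varieties are rationally connected, so $\rcd$ does not increase when $G$ is
replaced by a subgroup or a quotient.

We begin with the extraspecial groups. An extraspecial group of order
$p^{1+2k}$ is a central product of $k$ non-abelian groups of order $p^3$. Its
centre has order $p$ and equals its commutator subgroup, and the irreducible
representations which are non-trivial on the centre have dimension $p^k$. Let
$H$ be the non-abelian group of order $p^3$ and exponent $p$ if $p$ is odd, and
the dihedral group of order $8$ if $p=2$. All factors of the central product but
at most one can be taken to be $H$. See \cite[\S5.5]{Go} for these facts.

\begin{theor}\label{extra}
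Let $P$ be an extraspecial group of order $p^{1+2k}$ other than the quaternion
group $Q_8$. Then
$$
\rcd(P)=k(p-1)\,.
$$
Moreover $\crd(P)=k(p-1)$, except possibly if $k=1$, $p\geq5$ and $P$ has
exponent $p^2$. In that case $\crd(P)$ is $p-1$ or $p$.
\end{theor}
The group $Q_8$ does not act faithfully on $\BP^1$, so both of its invariants
equal $2$.

\beginProof
The lower bound is (\ref{ineq}) for the centre of $P$, with $r=1$, $s=0$ and
$e=k$.

For the construction, we first observe that each non-abelian group of order
$p^3$ acts faithfully on $\BC^p$, with its centre acting by scalars, and
preserves a non-zero rational function $\varphi$ which is homogeneous of degree
$p$. Index the coordinates by $\BZ/p$. Let $\zeta$ be a primitive $p$-th root of
unity and let $\eta^p=\zeta$. Generators and invariants are as follows.
$$
\begin{array}{lll}
H,\ p\mbox{ odd:}&(x_j)\mapsto(\zeta^jx_j),\ (x_{j+1}),
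&\varphi=x_0\cdots x_{p-1},\\[1mm]
\mbox{exponent }p^2,\ p\mbox{ odd:}&(x_j)\mapsto(\zeta^jx_j),\ (\eta x_{j+1}),
&\varphi=\sum_j\zeta^jx_j^p,\\[1mm]
H,\ p=2\mbox{:}&(x_0,x_1)\mapsto(ix_0,-ix_1),\ (x_1,x_0),
&\varphi=x_0x_1,\\[1mm]
Q_8\mbox{:}&(x_0,x_1)\mapsto(ix_0,-ix_1),\ (x_1,-x_0),
&\varphi=\frac{x_0^4-x_1^4}{x_0x_1}.
\end{array}
$$

Assume that $P$ is a central product of $P_1=H,P_2,\dots,P_k$, and let
$\varphi_1,\dots,\varphi_k$ be the corresponding functions. The group $P$ acts
faithfully on $(\BC^p)^{\otimes k}$ and preserves the cone of decomposable
tensors. Since the $\varphi_j$ have the same degree,
$$
\Phi(v_1\otimes\dots\otimes v_k):=\varphi_1(v_1)\cdots\varphi_k(v_k)
$$
is a well-defined invariant function on the open part of this cone where all
factors are defined and non-zero. Let $X$ be the hypersurface $\Phi=1$ in that
open set. It maps onto an open subset of $(\BP^{p-1})^{k-1}$ by
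$([v_2],\dots,[v_k])$. Locally over this base it is given by an equation
$x_0\cdots x_{p-1}=u$ in the coordinates of $v_1$, where $u$ is a unit on the
base. So $X$ is irreducible and rational of dimension $k(p-1)$. It meets a
general line of the cone, and hence spans $(\BC^p)^{\otimes k}$. Therefore $P$
acts faithfully on $X$.

The only remaining case is that $k=1$, $p$ is odd and $P$ has exponent $p^2$.
Then $P$ acts faithfully on the hypersurface $\sum_j\zeta^jx_j^p=1$ in $\BC^p$.
Its closure is a smooth hypersurface of degree $p$ in $\BP^p$. This is a Fano
variety, hence rationally connected \cite[V.2.13]{Ko}, and for $p=3$ it is a
rational surface. Finally $P\subset\GL_p(\BC)\subset\Cr_p(\BC)$.
\QED

Now we come to the question asked in the introduction. For a finite $p$-group
$P$, let $\ed(P)$ be the least dimension of a faithful complex representation.
It equals the essential dimension of $P$ over $\BC$ by \cite[Th. 4.1]{KM}; the
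proof below does not use this equality.

\begin{theor}\label{sharp}
Let $n=m(p-1)+t$ with $m\geq1$ and $0\leq t\leq p-2$. Let $X$ be a smooth
connected complex projective variety of dimension $n$ with $\chi(\cO_X)$ prime
to $p$, for instance a rationally connected one. Then every finite $p$-subgroup
$P$ of $\Bir(X)$ satisfies
$$
\ed(P)\leq p^m+t\,.
$$
Equality holds for some $p$-subgroup of $\Cr_n(\BC)$.
\end{theor}
\beginProof
Let $A$ be the group of central elements of $P$ of order dividing $p$, and
define $B$, $r$ and $s$ as in Theorem \ref{main}. Every non-trivial normal
subgroup of $P$ meets $A$ non-trivially. So a representation is faithful as soon
as it is faithful on $A$. Since $A/B$ embeds into $P/[P,P]$, there are $s$
one-dimensional representations of $P$ whose common kernel on $A$ is $B$. We
shall use that
$$
\Big\lfloor\frac{pn}{p-1}\Big\rfloor=mp+t\,.
$$
If $r=0$, the first assertion of Theorem \ref{main} gives
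$\ed(P)\leq s\leq mp+t\leq p^m+t$.

Assume that $r\geq1$. Put $B_0=B$. For $i=1,\dots,r$, let $U_i$ be an irreducible
representation of least dimension among those which are non-trivial on
$B_{i-1}$, and let $B_i$ be the kernel of $B_{i-1}$ on $U_i$. As $B$ acts on
$U_i$ by scalars, $B_i$ has index $p$ in $B_{i-1}$. Thus $B_r=1$, and the $U_i$
together with the $s$ one-dimensional representations form a faithful
representation. By construction
$$
\dim U_1\leq\dots\leq\dim U_r=:p^e\,,
$$
and $e\geq1$ by ($*$). Let $z$ generate $B_{r-1}$. The dimension of an
irreducible representation on which $z$ acts non-trivially is a power of $p$ and
is at least $p^e$. So Theorem \ref{main} applies. With $j=r+e-1$ it gives
$$
1\leq j\leq m\,,\qquad s\leq(m-j)p+t\,.
$$
Now $r\leq p^{r-1}$, and $p^{i+1}-p^i\geq p$ for $i\geq1$. Hence
$$
\ed(P)\leq rp^e+s\leq p^j+(m-j)p+t\leq p^m+t\,.
$$

For the last assertion, let $P_0$ be the central product of $m$ copies of $H$.
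By Theorem \ref{extra} it acts faithfully on a rational variety $X_0$ of
dimension $m(p-1)$. So $P=P_0\times(\BZ/p)^t$ acts faithfully on
$X_0\times\BC^t$ and embeds into $\Cr_n(\BC)$. Its centre has rank $t+1$, so a
faithful representation has at least $t+1$ irreducible summands. One of them is
non-trivial on the centre of $P_0$ and has dimension $p^m$. Therefore
$\ed(P)\geq p^m+t$.
\QED

{\bf Example: }The largest essential dimension of a $p$-subgroup of
$\Cr_n(\BC)$ takes the following values. The entries with $n<p-1$ are those of
\cite{Xu}.
$$
\begin{array}{c|cccccccc}
n&1&2&3&4&5&6&7&8\\\hline
p=2&2&4&8&16&32&64&128&256\\
p=3&1&3&4&9&10&27&28&81\\
p=5&1&2&3&5&6&7&8&25
\end{array}
$$

\begin{cor}
The least $N$ such that every finite nilpotent subgroup of $\Cr_n(\BC)$ embeds
into $\GL_N(\BC)$ satisfies $2^n\leq N\leq2^n+O(3^{n/2})$.
\end{cor}
\beginProof
The lower bound is attained by a $2$-group. A finite nilpotent group is the
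product of its Sylow subgroups. By \cite{Xu}, the product of those with $p>n+1$
is abelian with at most $n$ generators, so it embeds into $\GL_n(\BC)$. By
Theorem \ref{sharp}, the primes $2$ and $3$ contribute at most $2^n$ and
$3^{n/2}+1$. Each of the fewer than $n$ other primes contributes at most
$5^{n/4}+n$.
\QED

The term $r$ in (\ref{ineq}) is sharp in many cases too. Let $p$ be odd, let $V$
be a finite-dimensional $\BF_p$-vector space, and let $W$ be a non-zero space of
alternating forms on $V$ whose radicals have zero intersection. Define
$\beta:V\times V\to W^*$ by $\beta(v,v')(\omega)=\omega(v,v')$, and let $P_W$ be
the set $V\times W^*$ with the product
$$
(v,y)(v',y')=\big(v+v',\ y+y'+\tfrac12\beta(v,v')\big)\,.
$$
These are exactly the non-abelian groups of exponent $p$ whose centre equals
their commutator subgroup. The characters of the centre $W^*$ correspond to the
forms $\omega\in W$, and an irreducible representation with central character
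$\omega$ has dimension $p^{(\rk\omega)/2}$. Let $R(W)$ be the least number of
alternating forms of rank two whose span contains $W$. This is the alternating
analogue of the rank of a bilinear map.

\begin{theor}\label{rank}
For all subspaces $W_0\subset W_1\subset W$ with $\dim W_1/W_0=1$ one has
$$
\dim W_0+\min_{\omega\in W_1\setminus W_0}\frac{\rk\omega}2
\ \leq\ \frac{\rcd(P_W)}{p-1}\ \leq\ \frac{\crd(P_W)}{p-1}\ \leq\ R(W)\,.
$$
\end{theor}
\beginProof
Let $G$ be the quotient of $P_W$ by the annihilator of $W_1$ in $W^*$. Its
commutator subgroup is the central subgroup $A=W_1^*$, of rank $\dim W_0+1$. Let
$z$ generate the annihilator of $W_0$ in $A$. The characters of $A$ which are
non-trivial on $z$ are those given by $W_1\setminus W_0$. So the first inequality
follows from (\ref{ineq}) and $\rcd(G)\leq\rcd(P_W)$.

For the last inequality, put $R=R(W)$ and choose forms
$a_1\wedge b_1,\dots,a_R\wedge b_R$, with $a_i,b_i\in V^*$, whose span
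$\widetilde W$ contains $W$. They are linearly independent by minimality. Thus
$H^R$ can be identified with $(\BF_p^2)^R\times\widetilde W^*$, with a product
as above. Let $N\subset\widetilde W^*$ be the annihilator of $W$. Then
$$
P_W\to H^R/N\,,\qquad(v,y)\mapsto\big((a_i(v),b_i(v))_i\,,\ y\big)
$$
is a homomorphism. It is injective, because a common zero of the $a_i$ and $b_i$
lies in the radical of every form in $W$.

The group $H$ acts faithfully on the torus $T=\{x_0\cdots x_{p-1}=1\}$ of
dimension $p-1$, and its centre acts by translations. Hence $H^R/N$ acts
faithfully on $T^R/N$. This quotient is again a torus, so it is rational of
dimension $R(p-1)$.
\QED

The lower bound has the same shape as the bounds which the substitution method
gives for the rank of a bilinear map \cite{BCS}. In part (b) below, the number
$2f-h$ is the one found by Winograd \cite{Wi} for the complexity of
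multiplication in the algebra.

\begin{cor}
Let $p$ be odd.
\begin{enumerate}
\item[(a)] The free group of class two and exponent $p$ on $k\geq2$ generators
has Cremona dimension $(p-1)k(k-1)/2$.
\item[(b)] Let $g\in\BF_p[x]$ have degree $f\geq1$ and $h$ distinct irreducible
factors, and assume that $p\geq2f-2$. The group of upper unitriangular
$3\times3$ matrices over $S=\BF_p[x]/(g)$ has Cremona dimension $(p-1)(2f-h)$.
\end{enumerate}
In both cases $\rcd$ takes the same value.
\end{cor}
\beginProof
In (a), $W$ is the space of all alternating forms on $\BF_p^k$. It has a basis
of forms of rank two. Both bounds in Theorem \ref{rank} equal $\dim W$ if we take
$W_1=W$.

In (b), the group is $P_W$, where $V=S\oplus S$ and $W$ consists of the forms
$$
\omega_\ell\big((a,b),(a',b')\big)=\ell(ab'-a'b)
$$
with $\ell:S\to\BF_p$ linear. The algebra $S$ is a product of $h$ local algebras
$\BF_p[x]/(g_i)$ of dimensions $f_i$. A product of two polynomials of degree less
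than $f_i$ is determined linearly by its values at $2f_i-1$ points of
$\BP^1(\BF_p)$, where the value at infinity is the coefficient of $x^{2f_i-2}$.
There are enough points because $p+1\geq2f-1$. Each of these values is a linear
form in the first factor times a linear form in the second. Hence
$R(W)\leq\sum_i(2f_i-1)=2f-h$.

Each local factor has a unique minimal ideal. Choose a non-zero element $z_i$ in
it. Let $W_1$ be defined by $\ell(z_1)=\dots=\ell(z_h)$, and let $W_0$ be the
subspace where this common value is zero. Then $\dim W_0=f-h$. If
$\omega_\ell\in W_1\setminus W_0$, the radical of the form $\ell(ab)$ is an ideal
of $S$ which contains no $z_i$, so it is zero. Thus $\rk\omega_\ell=2f$, and the
lower bound in Theorem \ref{rank} is $2f-h$ as well.
\QED

Finally, Theorem \ref{main} applies to simple groups through their
$p$-subgroups. For the projective special linear groups, the following bound is
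larger than the one given by the ranks of abelian $p$-subgroups by a factor of
about $p$ when $N$ is large.

\begin{cor}
If $N\geq3$, then
$$
\rcd\big({\rm PSL}_N(\BF_{p^f})\big)\geq(p-1)\,f\,
\Big\lfloor\frac{(N-1)^2}4\Big\rfloor\,.
$$
\end{cor}
\beginProof
Write $N-1=a+b$ with $|a-b|\leq1$. Let $G$ be the group of block upper
triangular matrices whose diagonal blocks are the identity matrices of sizes $a$,
$1$ and $b$. It embeds into ${\rm PSL}_N(\BF_{p^f})$. The matrices which differ
from the identity only in the upper right $a\times b$ block form a central
elementary abelian subgroup $A$ of rank $fab$. Every block of rank one gives a
commutator, so $A=[G,G]$. Now apply (\ref{ineq}) with $r=fab$, $s=0$ and, by
($*$), $e=1$.
\QED

\end{document}
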